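\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Circle}{\mathbb{S}}
\newcommand{\Diff}{\mathcal{D}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\rexp}{\mathfrak{exp}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Minimizing geodesics]{Minimizing geodesics on diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the right-invariant Sobolev metrics on the diffeomorphism
group of a closed manifold whose short geodesics are shorter than all
other curves with the same endpoints. For the $H^s$ metric this holds
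exactly when $s>1/2$ on the circle, and exactly when $s\ge1$ in higher
dimensions. In this range a geodesic minimizes the energy among nearby
curves up to its first conjugate point. The proofs rest on an
isoperimetric inequality for closed curves of diffeomorphisms.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Diff$ be the identity component of the group of smooth
diffeomorphisms of a closed manifold $M$. The $H^s$ inner product of
vector fields defines a right-invariant metric on $\Diff$, whose
geodesics obey equations of hydrodynamical type \cite{ArnKhe}. For the
circle $M=\Circle$ and integers $s\ge1$, Constantin and Kolev \cite{CK}
proved that the Riemannian exponential map is a smooth local chart, and
stated that short geodesics minimize length. The chart property has
since been extended to all real $s\ge1/2$ on the circle \cite{EK} and to
closed manifolds \cite{BHM}.

Much less is known about the minimizing property. The metric is weak, so
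a curve can leave a normal neighborhood after travelling an arbitrarily
short distance, and the Gauss lemma says nothing about such a
competitor.\footnote{~This difficulty goes back to \cite{EM} and is
explained in \cite[Section 5]{EK}. It also affects the argument given
for \cite[Theorem 4]{CK}, which compares curves by their polar
coordinates.} For this reason Escher and Kolev \cite{EK} obtain only a
local minimum of the length. The obstacle is real: the geodesic distance
vanishes identically for $s\le1/2$ on the circle \cite{MM,BBHM} and for
$s<1$ in higher dimensions \cite{JM}. To our knowledge, minimality among
all curves was established on $\Diff$ in two situations. If
$s>\frac12\dim M+1$, the metric is strong on a Sobolev completion and
the classical argument applies there, cf. \cite{BV}. For the
$H^{\dv}$ metric, which is the $H^1$ metric when $M=\Circle$, it is a
theorem of Gallou\"et and Vialard \cite{GV}. They adapt the method of
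Brenier \cite{Bre} for the $L^2$ metric on volume-preserving
diffeomorphisms (see also \cite{DHM}), which uses an isometric embedding
of the group into an $L^2$ space of maps.

We settle the question for every $s\ge0$ and every $M$. Short geodesics
are the unique shortest curves between their endpoints if
\begin{equation}\label{range}
s>\tfrac12\quad(\dim M=1),\qquad\qquad s\ge1\quad(\dim M\ge2),
\end{equation}
that is, whenever the distance does not vanish (Theorem \ref{main}). In
the same range, long geodesics minimize the energy among nearby curves
up to the first conjugate point, and not beyond it (Theorem
\ref{jacobi}). On the circle we go past the Sobolev scale: for a
monotone doubling Fourier symbol $a$, geodesics are locally minimizing
if and only if $\sum1/a(k)<\infty$ (Theorem \ref{symbols}).

As in \cite{Bre}, we expand the energy of a competitor around that of
the geodesic. By conservation of momentum, the cross term is the
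integral of a right-invariant one-form over a closed curve in $\Diff$,
and we bound it by the square of the length of that curve. No isometric
embedding is needed. Section 2 contains this isoperimetric inequality.
The metrics are introduced in Section 3, short geodesics are treated in
Section 4 and long ones in Section 5. The last section examines the
threshold on the circle. It also shows that the exponential map is not
locally injective for $0<s<1/2$.

\section{The diffeomorphism group}

The results of this section involve no metric on $\Diff$. We fix a
closed connected Riemannian manifold $M$. In dimension one we take
$M=\Circle=\mathbb{R}/\mathbb{Z}$ and regard vector fields as periodic
functions. The space $\X$ of smooth vector fields carries the usual
bracket, which on $\Circle$ is $[\xi,\zeta]=\xi\zeta_x-\zeta\xi_x$. We
write $(\cdot,\cdot)$ for the $L^2$ product, $\norm{\cdot}_r$ for the
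$H^r$ norm and $J_\varphi>0$ for the Jacobian of $\varphi\in\Diff$. On
$\Circle$ we take $\norm{f}_1^2=\norm{f}_0^2+\norm{f_x}_0^2$.

Curves in $\Diff$ are always piecewise $C^1$. The \emph{velocity} of a
curve $\eta$ is $z=\eta_t\circ\eta^{-1}$, and it is unchanged by right
translations. Let $\Ad_\varphi\xi=(D\varphi\cdot\xi)\circ\varphi^{-1}$.
If $\varphi$ and $\eta$ have velocities $u$ and $z$, then
$\varphi\circ\eta$ has velocity
\begin{equation}\label{product}
v=u+\Ad_\varphi z.
\end{equation}

We need two auxiliary norms on $\X$, denoted $\norm{\cdot}_*$ and
$\abs{\cdot}$. If $\dim M\ge2$, let
\begin{equation*}
\norm{\xi}_*=\norm{\xi}_0+\norm{\dv\xi}_0,\qquad\abs{m}=\norm{m}_{C^1}.
\end{equation*}
On the circle, let
\begin{equation*}
\norm{\xi}_*=\inf\sum_j\norm{\xi_j}_0^{1/2}\norm{\xi_j}_1^{1/2},
\qquad\abs{m}=\norm{m}_1,
\end{equation*}
the infimum being over all finite decompositions $\xi=\sum\xi_j$ in
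$\X$.\footnote{~This is a norm for the Besov space $B^{1/2}_{2,1}$.
Lemma \ref{young} is a form of the classical embeddings between Besov
spaces and functions of bounded quadratic variation \cite{Pee}, and an
endpoint case of Young's inequality \cite{You}.} A seminorm bounded by
$C\norm{\xi}_0^{1/2}\norm{\xi}_1^{1/2}$ is then bounded by
$C\norm{\xi}_*$, and an operator bounded on both $L^2$ and $H^1$ is
bounded for $\norm{\cdot}_*$. In particular
\begin{equation}\label{module}
\norm{m\xi}_*\le C\abs{m}\,\norm{\xi}_*\qquad\text{on }\Circle.
\end{equation}
In every dimension $\Ad_\varphi^{-1}$ is bounded for $\norm{\cdot}_*$,
with a norm controlled by the $C^2$ norms of $\varphi$ and
$\varphi^{-1}$. On $\Circle$ this follows from
$\Ad_\varphi^{-1}\xi=(\xi\circ\varphi)/\varphi_x$, and otherwise from
\begin{equation*}
\dv(\Ad_\varphi^{-1}\xi)=(\dv\xi)\circ\varphi
-d(\log J_\varphi)(\Ad_\varphi^{-1}\xi).
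\end{equation*}

\begin{thm}\label{iso}
There is a constant $C_0$, depending only on $M$, such that for every
$m\in\X$ and every closed curve $\eta:[0,T]\to\Diff$ with velocity $z$,
\begin{equation*}
\Bigl|\int_0^T(m,z)\,dt\Bigr|\le C_0\,\abs{m}\,
\Bigl(\int_0^T\norm{z}_*\,dt\Bigr)^2.
\end{equation*}
\end{thm}

Two lemmas prepare the proof. For $g\in C^\infty(\Circle)$, define the
quadratic variation $V(g)$ by
\begin{equation*}
V(g)^2=\sup\Bigl\{\sum_{i=1}^n\abs{g(x_i)-g(x_{i-1})}^2;\quad
x_0<\dots<x_n=x_0+1\Bigr\}.
\end{equation*}
This seminorm satisfies $V(g\circ\chi)=V(g)$ for all $\chi\in\Diff$.

\begin{lem}\label{young}
For $f,g\in C^\infty(\Circle)$ we have
\begin{equation*}
\norm{f}_{L^\infty}\le2\norm{f}_*,\qquad V(f)\le2\norm{f}_*,\qquad
\abs{(f,g_x)}\le2\sqrt2\,\norm{f}_*V(g).
\end{equation*}
\end{lem}

\begin{proof}
It suffices to prove these bounds for $f\ne0$ with
$\norm{f}_0^{1/2}\norm{f}_1^{1/2}$ in place of $\norm{f}_*$. The first
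follows from $f^2\le\norm{f}_0^2+2\norm{f}_0\norm{f_x}_0$. For the
second, note that
$(\alpha-\beta)^2\le2\bigl|\alpha|\alpha|-\beta|\beta|\bigr|$ for real
$\alpha,\beta$. Since $(f|f|)_x=2|f|f_x$, we get
$V(f)^2\le4\int|ff_x|\le4\norm{f}_0\norm{f}_1$.

For the third, let $0<h\le1$ and $n=\lfloor1/h\rfloor\ge1/(2h)$.
Integrating in $x$ the inequality
$\sum_{i=1}^{n}|g(x+ih)-g(x+(i-1)h)|^2\le V(g)^2$ gives
\begin{equation*}
\norm{g(\cdot+h)-g}_0^2\le2h\,V(g)^2.
\end{equation*}
Hence the average $g^h=\frac1h\int_0^hg(\cdot+y)\,dy$ satisfies
$\Vert g-g^h\Vert_0\le\sqrt{2h}\,V(g)$ and
$\Vert g^h_x\Vert_0\le\sqrt{2/h}\,V(g)$. Therefore
\begin{equation*}
\abs{(f,g_x)}\le|(f_x,g-g^h)|+|(f,g^h_x)|
\le\sqrt2\,\bigl(h^{1/2}\norm{f}_1+h^{-1/2}\norm{f}_0\bigr)V(g),
\end{equation*}
and we take $h=\norm{f}_0/\norm{f}_1$.
\end{proof}

In higher dimensions we use the action of $\Diff$ on half-densities,
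which also underlies \cite{GV}. For $f\in C^\infty(M)$ put
\begin{equation*}
U_\chi f=(f\circ\chi)\sqrt{J_\chi},\qquad
\Lie_\xi f=df(\xi)+\tfrac12f\dv\xi.
\end{equation*}
The operators $U_\chi$ are unitary on $L^2(M)$ and satisfy
$U_{\eta\circ\chi}=U_\chi U_\eta$. The operators $\Lie_\xi$ are
skew-symmetric and satisfy
$[\Lie_\xi,\Lie_\zeta]=\Lie_{[\xi,\zeta]}$. Along a curve $\eta$ with
velocity $z$,
\begin{equation}\label{unitary}
\partial_t\,U_\eta f=U_\eta\Lie_zf,\qquad
\norm{\Lie_zf}_0\le C\norm{f}_{C^1}\norm{z}_*.
\end{equation}
Fix an embedding $(g_1,\dots,g_N):M\to\mathbb{R}^N$. The $dg_j$ span
each cotangent space, so the one-form dual to $m\in\X$ can be written as
$\sum_{j=1}^Nf_j\,dg_j$ with $\norm{f_j}_{C^1}\le C\abs{m}$. Setting
$g_0=1$ and $f_0=-\sum_{j=1}^Nf_jg_j$, we obtain a representation of
Clebsch type (cf. \cite{MW}):
\begin{equation}\label{clebsch}
\sum_{j=0}^Nf_jg_j=0,\qquad
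(m,\xi)=\sum_{j=0}^N(f_j,\Lie_\xi g_j),\quad\xi\in\X.
\end{equation}

Given $m\in\X$ and $\chi\in\Diff$, define a bilinear form on $\X$ by
\begin{equation*}
\Omega_\chi(\xi,\zeta)=
\begin{cases}
\bigl(m\xi,(\zeta\circ\chi)_x\bigr)&\text{if }M=\Circle,\\[2pt]
\sum_{j=0}^N(\Lie_\xi g_j,U_\chi\Lie_\zeta f_j)&\text{if }\dim M\ge2.
\end{cases}
\end{equation*}
On the circle, Lemma \ref{young}, \eqref{module} and the invariance of
$V$ show that
\begin{equation}\label{bound}
\abs{\Omega_\chi(\xi,\zeta)}\le C\abs{m}\,\norm{\xi}_*\norm{\zeta}_*
\quad\text{with $C$ independent of $\chi$}.
\end{equation}
In higher dimensions \eqref{bound} follows from \eqref{unitary} and the
unitarity of $U_\chi$.

\begin{lem}\label{area}
Let $\eta:[0,T]\to\Diff$ be a curve with velocity $z$ and
$\eta(0)=\eta(T)=Id$. Then
\begin{equation}\label{areaformula}
\int_0^T(m,z)\,dt=\int_0^T\!\!\int_0^t
\Omega_{\eta(\tau)\circ\eta(t)^{-1}}\bigl(z(t),z(\tau)\bigr)\,d\tau\,dt
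+\nu\int_\Circle m\,dx.
\end{equation}
The last term is present only on the circle, where $\nu\in\mathbb{Z}$ is
the winding number of the closed paths $t\mapsto\eta(t,x)$.
\end{lem}

\begin{proof}
On the circle, lift $\eta$ to $\mathbb{R}$ so that $\eta(0,x)=x$ and
$\eta(T,x)=x+\nu$. Let $F$ be a primitive of $m$ on $\mathbb{R}$, and
put $g(t)=Id-\eta(t)^{-1}$, a periodic function. A change of variables
gives
\begin{equation*}
\frac{d}{dt}\int_0^1F\circ\eta\,dx=\int_0^1(mz)\circ\eta\,dx
=(m,z)-(mz,g_x).
\end{equation*}
The time integral of the left side is $\nu\int_\Circle m\,dx$. It
remains to insert
\begin{equation*}
g(t)=(\eta(t)-Id)\circ\eta(t)^{-1}
=\int_0^tz(\tau)\circ\eta(\tau)\circ\eta(t)^{-1}\,d\tau.
\end{equation*}

If $\dim M\ge2$, then
$(m,z)=\sum_j(U_\eta f_j,\partial_tU_\eta g_j)$ by \eqref{unitary} and
\eqref{clebsch}. The curve is closed, so the time integral is unchanged
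when $U_{\eta(t)}f_j$ is replaced by
\begin{equation*}
U_{\eta(t)}f_j-f_j=\int_0^tU_{\eta(\tau)}\Lie_{z(\tau)}f_j\,d\tau.
\end{equation*}
Since $U_{\eta(t)}^{-1}U_{\eta(\tau)}=U_{\eta(\tau)\circ\eta(t)^{-1}}$,
this is \eqref{areaformula}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
After a right translation, $\eta(0)=Id$. The double integral in
\eqref{areaformula} is estimated by \eqref{bound}. On the circle,
$\abs{\nu}\le2\int_0^T\norm{z}_*dt$ by Lemma \ref{young}, and
$\abs{\nu}\le\nu^2$ because $\nu$ is an integer.
\end{proof}

\section{Riemannian structures on $\Diff$}

Let $A:\X\to\X$ be a continuous linear operator, symmetric and positive
definite for the $L^2$ product. Put
$\langle\xi,\zeta\rangle=(A\xi,\zeta)$ and let $\norm{\cdot}$ be the
associated norm. In the right-invariant metric defined by $A$, a curve
$\psi$ with velocity $v$ has length and energy
\begin{equation*}
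l(\psi)=\int\norm{v}\,dt,\qquad E(\psi)=\int\norm{v}^2dt.
\end{equation*}
The geodesic distance $d$ is the infimum of the lengths of the curves
joining two points. A curve is \emph{minimizing} if its length equals
the distance between its endpoints. It is \emph{locally minimizing} if
its restriction to some neighborhood of each time is minimizing.

Two classes of metrics will be considered. The metric has \emph{order}
$s$ if $A$ is a classical pseudodifferential operator of order $2s$ with
positive definite principal symbol. Then $\norm{\cdot}$ is equivalent to
$\norm{\cdot}_s$. The metrics of \cite{CK} are of this kind, and so is
the \emph{$H^s$ metric} $A=(1+\Delta)^s$, where $\Delta\ge0$ is the
Bochner Laplacian. On the circle, the metric has \emph{symbol} $a$ if
$Ae^{2\pi ikx}=a(k)e^{2\pi ikx}$, where $a$ is positive, even and of
polynomial growth. We then write
\begin{equation*}
S_N=\sum_{j\in\mathbb{Z}}\frac1{a(Nj)}\in(0,\infty],\qquad N\ge1.
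\end{equation*}

A smooth curve $\varphi$ with velocity $u$ is a \emph{geodesic} if it
satisfies the Euler equation
$\langle u_t,\xi\rangle=\langle u,[u,\xi]\rangle$ for all $\xi\in\X$. On
the circle this reads
\begin{equation}\label{euler}
(Au)_t+u\,(Au)_x+2u_x\,Au=0.
\end{equation}
Taking $\xi=u$ shows that $\norm{u}$ is constant. Suppose that
$\varphi(0)=Id$ and let $m=Au(0)$. Since
$\partial_t\Ad_\varphi\xi=-[u,\Ad_\varphi\xi]$, the Euler equation is
equivalent to the conservation of momentum
\begin{equation}\label{momentum}
\langle u(t),\Ad_{\varphi(t)}\xi\rangle=(m,\xi),\qquad\xi\in\X.
\end{equation}
The following known result will be used only for the statement about
neighborhoods in Theorem \ref{main}.

\begin{prop}[\cite{CK,EK,BHM}]\label{chart}
Consider the $H^s$ metric, with $s\ge1/2$ if $M=\Circle$ and $s\ge1$
otherwise. For $u_0$ in a neighborhood of $0\in\X$ there is a unique
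geodesic $\varphi(t;u_0)$, $0\le t\le1$, issuing from $Id$ with velocity
$u_0$, and it depends smoothly on $(t,u_0)$. The map
$\rexp(u_0)=\varphi(1;u_0)$ is a smooth diffeomorphism between
neighborhoods of $0\in\X$ and $Id\in\Diff$.
\end{prop}

We call a metric \emph{admissible} if there is a constant $\kappa$ with
\begin{equation}\label{admissible}
\norm{\xi}_*\le\kappa\norm{\xi},\qquad\xi\in\X.
\end{equation}

\begin{lem}\label{embedding}
A metric on the circle whose symbol is nondecreasing in $\abs{k}$ and
satisfies $S_1<\infty$ is admissible, with $\kappa^2=CS_1$ for an
absolute constant $C$. Every metric of order $s$ in the range
\eqref{range} is admissible.
\end{lem}

\begin{proof}
Let $\Pi_0$ be the projection onto constants and $\Pi_j$, $j\ge1$, the
projection onto the frequencies $2^{j-1}\le\abs{k}<2^j$. Then
\begin{equation*}
\norm{\xi}_*\le C\sum_{j\ge0}2^{j/2}\norm{\Pi_j\xi}_0
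\le C\Bigl(\frac1{a(0)}+\sum_{j\ge1}\frac{2^j}{a(2^{j-1})}\Bigr)^{1/2}
\norm{\xi}.
\end{equation*}
By monotonicity, $2^j/a(2^{j-1})$ is at most four times the sum of
$1/a(k)$ over $2^{j-2}<k\le2^{j-1}$. This proves the first claim.
Applied to $a(k)=(1+4\pi^2k^2)^s$, it gives the second claim on the
circle. In higher dimensions the second claim is immediate.
\end{proof}

\section{Minimizing property of the geodesics}

We begin with a criterion that is valid for all admissible metrics. It
places no restriction on the competing curves.

\begin{thm}\label{criterion}
Let $\varphi:[0,T]\to\Diff$ be a geodesic of an admissible metric, with
velocity $u$ and $\varphi(0)=Id$. Let $m=Au(0)$, and let $K$ be a bound
for the norms of the operators $\Ad_{\varphi(t)}^{-1}$ with respect to
$\norm{\cdot}_*$. If
\begin{equation}\label{small}
2\,C_0\,\kappa^2K^2\abs{m}\,T<1,
\end{equation}
then $l(\psi)\ge l(\varphi)$ for every curve $\psi$ from $Id$ to
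$\varphi(T)$, with equality only if $\psi$ is a monotone
reparametrization of $\varphi$. In particular, all geodesics of an
admissible metric are locally minimizing.
\end{thm}

\begin{proof}
Let $\psi$ be defined on $[0,1]$, with velocity $v$. Put
$\rho=l(\psi)/T$ and $c=\norm{u}=l(\varphi)/T$. Choose a nondecreasing
piecewise $C^1$ map $\lambda$ of $[0,1]$ onto $[0,T]$ with
$\norm{v}=\rho\lambda'$. Such a map is given by normalized arc length,
or by $\lambda(t)=Tt$ if $\rho=0$. The curve
\begin{equation*}
\eta(t)=\varphi(\lambda(t))^{-1}\circ\psi(t)
\end{equation*}
is closed. If $z$ is its velocity, then \eqref{product} and
\eqref{momentum} give
\begin{equation*}
v=\lambda'\,u(\lambda)+w,\qquad w=\Ad_{\varphi(\lambda)}z,\qquad
\langle u(\lambda),w\rangle=(m,z).
\end{equation*}
Expanding $\norm{v}^2$, we find
\begin{equation*}
\norm{w}^2=\lambda'h,\qquad h=(\rho^2-c^2)\lambda'-2(m,z).
\end{equation*}
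Where $\lambda'=0$, the quantities $w$, $z$ and $h$ all vanish. Thus
$h\ge0$ everywhere. With $\Lambda=\int_0^1\norm{w}dt$, the
Cauchy--Schwarz inequality yields
\begin{equation*}
\Lambda^2\le T\int_0^1h\,dt
=l(\psi)^2-l(\varphi)^2-2T\int_0^1(m,z)\,dt.
\end{equation*}
Now $\norm{z}_*\le K\norm{w}_*\le K\kappa\norm{w}$, so Theorem \ref{iso}
implies
\begin{equation*}
l(\psi)^2-l(\varphi)^2\ge\bigl(1-2\,C_0\,\kappa^2K^2\abs{m}\,T\bigr)\Lambda^2.
\end{equation*}
By \eqref{small} we get $l(\psi)\ge l(\varphi)$. Equality forces $z=0$,
that is, $\psi=\varphi\circ\lambda$.

For the last assertion, apply the criterion to the geodesics
$t\mapsto\varphi(t_0+t)\circ\varphi(t_0)^{-1}$. For these, $\abs{m}$ and
$K$ are bounded locally uniformly in $t_0$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Endow $\Diff$ with the $H^s$ metric, $s\ge0$.

\textup{(i)} If $s$ satisfies \eqref{range}, then all geodesics are
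locally minimizing. Moreover, $Id$ has a neighborhood $\mathcal{U}$ with
the following property. If $\varphi_1\circ\varphi_0^{-1}\in\mathcal{U}$
and $u_0=\rexp^{-1}(\varphi_1\circ\varphi_0^{-1})$, then
\begin{equation*}
d(\varphi_0,\varphi_1)=\norm{u_0},
\end{equation*}
and the geodesic $t\mapsto\rexp(tu_0)\circ\varphi_0$ is, up to
reparametrization, the only shortest curve in $\Diff$ from $\varphi_0$
to $\varphi_1$.

\textup{(ii)} For all other values of $s$, no nonconstant curve is
minimizing.
\end{thm}

\begin{proof}
In case (i) the metric is admissible by Lemma \ref{embedding}. By
right-invariance we may assume $\varphi_0=Id$. By Proposition
\ref{chart}, the constant $K$ of the geodesic $\varphi(\cdot\,;u_0)$
stays bounded as $u_0\to0$ in $\X$, while $\abs{Au_0}\to0$. Hence
\eqref{small} holds with $T=1$ on an open neighborhood $\mathcal{W}$ of
zero on which $\rexp$ is a diffeomorphism. We take
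$\mathcal{U}=\rexp(\mathcal{W})$ and apply Theorem \ref{criterion}.

Part (ii) is known: $d$ vanishes identically for $s\le1/2$ on the circle
\cite{BBHM} and for $s<1$ if $\dim M\ge2$ \cite{JM}, whereas nonconstant
curves have positive length.
\end{proof}

\section{Conjugate points}

In this section the metric has order $s$ in the range \eqref{range}. We
fix a geodesic $\varphi:[0,T]\to\Diff$ with $\varphi(0)=Id$ and initial
momentum $m$. Define
\begin{equation*}
G(t)=\Ad_{\varphi(t)}^*A\,\Ad_{\varphi(t)},\qquad
(B\zeta,\xi)=(m,[\xi,\zeta]),
\end{equation*}
where the star denotes the $L^2$ adjoint. The operator $B$ is a
skew-symmetric differential operator of first order. Pseudodifferential
operators are invariant under changes of coordinates, so $G(t)$ and
$G(t)^{-1}$ are smooth families of such operators, of orders $2s$ and
$-2s$, with positive definite principal symbols.

Differentiate \eqref{momentum} along a family of geodesics
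$\varphi\circ\eta_\varepsilon$ with $\eta_0\equiv Id$. For
$Y=\partial_\varepsilon\eta_\varepsilon|_{\varepsilon=0}$ this gives the
Jacobi equation in the form used in \cite{MP},
\begin{equation}\label{jacobieq}
GY_t+BY=p,\qquad\text{$p$ independent of $t$}.
\end{equation}
A time $t_*>0$ is \emph{conjugate} if \eqref{jacobieq} has a smooth
solution $Y\not\equiv0$ with $Y(0)=Y(t_*)=0$.

Let $\delta$ be the uniform distance between diffeomorphisms if
$M=\Circle$, and the sum of the uniform distance and $d$ if
$\dim M\ge2$. It is right-invariant. The left translations by
$\varphi(t)^{-1}$ are uniformly Lipschitz for $\delta$, because the
operators $\Ad_{\varphi(t)}^{-1}$ are uniformly bounded on $H^s$.

\begin{thm}\label{jacobi}
If $(0,T]$ contains no conjugate time, there is $\varepsilon>0$ such
that $E(\psi)>E(\varphi)$ for every curve $\psi\ne\varphi$ on $[0,T]$
with the endpoints of $\varphi$ and with
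$\sup_t\delta(\psi(t),\varphi(t))<\varepsilon$. If $(0,T)$ contains a
conjugate time, there are curves with these endpoints and of smaller
energy arbitrarily close to $\varphi$ in the $C^\infty$ topology.
\end{thm}

The derivatives of $\psi$ are not assumed to be uniformly close to those
of $\varphi$, so a Taylor expansion of $E$ is not available. The next
lemma takes its place.

\begin{lem}\label{continuity}
We have $\Omega_{Id}(\xi,\zeta)=(P\zeta,\xi)$, where $P$ is a
differential operator of first order with $P-P^*=B$. Moreover,
$\Omega_\chi(\xi,\zeta)\to\Omega_{Id}(\xi,\zeta)$ as
$\delta(\chi,Id)\to0$, uniformly for $\norm{\xi}_s,\norm{\zeta}_s\le1$.
\end{lem}

\begin{proof}
On the circle $P=m\,\partial_x$, and $P-P^*=B$ is clear. Fix
$1/2<\sigma<s$. By Lemma \ref{embedding}, removing the frequencies above
$n$ changes $\xi$ and $\zeta$ by $O(n^{\sigma-s})$ in the norm
$\norm{\cdot}_*$. In view of \eqref{bound}, it is enough to treat
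trigonometric polynomials of degree at most $n$, with $n$ fixed. For
these,
\begin{equation*}
\abs{(\Omega_\chi-\Omega_{Id})(\xi,\zeta)}
=\bigl|\bigl((m\xi)_x,\zeta\circ\chi-\zeta\bigr)\bigr|
\le C_n\,\delta(\chi,Id).
\end{equation*}

If $\dim M\ge2$, put $k_\chi=\sum_jg_j\cdot(f_j\circ\chi)$ and expand
\begin{multline*}
\Omega_\chi(\xi,\zeta)=\sum_j\bigl(U_\chi^{-1}\,dg_j(\xi),\Lie_\zeta f_j\bigr)
+\frac12\sum_j\bigl(g_j\dv\xi,U_\chi\,df_j(\zeta)\bigr)\\
+\frac14\bigl(k_\chi\dv\xi,U_\chi\dv\zeta\bigr).
\end{multline*}
By \eqref{clebsch}, $k_{Id}=0$. An integration by parts therefore gives
a first order operator $P$. Also
\begin{equation*}
\Omega_{Id}(\xi,\zeta)-\Omega_{Id}(\zeta,\xi)
=\sum_j\bigl(f_j,[\Lie_\xi,\Lie_\zeta]g_j\bigr)=(m,[\xi,\zeta]),
\end{equation*}
which says that $P-P^*=B$. The last term of the expansion tends to zero
because $\norm{k_\chi}_{L^\infty}\le C\delta(\chi,Id)$. For the other
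terms, integrate \eqref{unitary} along curves from $Id$ to $\chi$ to
obtain
\begin{equation}\label{strong}
\Vert U_\chi^{\pm1}h-h\Vert_0\le C\norm{h}_{C^1}d(\chi,Id).
\end{equation}
The $U_\chi$ are unitary and bounded subsets of $H^1$ are precompact in
$L^2$. Hence $U_\chi^{\pm1}h\to h$ in $L^2$, uniformly for $h$ in such a
subset. We apply this to $h=dg_j(\xi)$ and $h=df_j(\zeta)$.
\end{proof}

For $z\in\Hs=L^2([0,T];H^s)$ put $Y(t)=\int_0^tz$ and
\begin{equation*}
Q(z)=\int_0^T(Gz,z)\,dt,\qquad I(z)=Q(z)+\int_0^T(BY,z)\,dt.
\end{equation*}
Then $Q^{1/2}$ is an equivalent Hilbert norm on $\Hs$. Since $s>1/2$,
first order operators are compact from $H^s$ to $H^{-s}$. Thus, if
$z_n\rightharpoonup z$ in $\Hs$, then $BY_n\to BY$ and $PY_n\to PY$ in
$L^2([0,T];H^{-s})$, by dominated convergence. It follows that
$\int(BY,z)\,dt$ and $\int(PY,z)\,dt$ are weakly sequentially continuous
functions of $z$.

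Let $\Hs_t$ consist of the $z\in\Hs$ that vanish on $(t,T]$ and have
$\int_0^Tz=0$. Integrating by parts in time, we see that on $\Hs_T$
\begin{equation}\label{index}
I(z)=Q(z)+2\int_0^T(PY,z)\,dt,
\end{equation}
and that the symmetric bilinear form associated with $I$ is
$\int_0^T(Gz+BY,\tilde z)\,dt$. The following lemma is the classical
index argument, cf. \cite{MP}, with a regularity step added.

\begin{lem}\label{positivity}
If $(0,T]$ contains no conjugate time, then $I>0$ on
$\Hs_T\setminus\{0\}$. If $(0,T)$ contains one, then $I$ takes negative
values on $\Hs_T$.
\end{lem}

\begin{proof}
Suppose that $I$ is not positive definite on $\Hs_T$. Let $t_*$ be the
infimum of the $t$ for which it is not positive definite on $\Hs_t$. On
$\Hs_t$ we have $\abs{I-Q}\le CtQ$, so $t_*>0$. Choose $t_n\to t_*$ and
$z_n\in\Hs_{t_n}$ with $Q(z_n)=1$ and $I(z_n)\le0$. A weak limit point
$z$ lies in $\Hs_{t_*}$ and satisfies $Q(z)\le1$ and
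$\int(BY,z)\,dt\le-1$. So $z\ne0$ and $I(z)\le0$. On the other hand,
$I\ge0$ on $\Hs_{t_*}$, because $\bigcup_{t<t_*}\Hs_t$ is dense there.
Hence $z$ is in the kernel of the bilinear form on $\Hs_{t_*}$. This
means that \eqref{jacobieq} holds on $[0,t_*]$ with some $p\in H^{-s}$.

We claim that $Y$ is smooth. From $z=G^{-1}(p-BY)$ and $Y(t_*)=0$ we get
\begin{equation*}
\Gamma p=\int_0^{t_*}G^{-1}BY\,dt,\qquad\Gamma=\int_0^{t_*}G^{-1}dt.
\end{equation*}
The operator $\Gamma$ is elliptic of order $-2s$, its principal symbol
being an integral of positive definite matrices. If
$Y\in C([0,t_*];H^r)$, then $\Gamma p\in H^{r+2s-1}$, so $p\in H^{r-1}$
and $Y\in C^1([0,t_*];H^{r+2s-1})$. As $2s-1>0$, iteration shows that
$Y$ is smooth in space, and then in time by \eqref{jacobieq}. Thus $t_*$
is conjugate.

Conversely, let $t_*<T$ be conjugate. Extend the corresponding field $Y$
by zero and put $z=Y_t$. Then $z\in\Hs_T$ and $I(z)=0$. If $I$ were
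nonnegative on $\Hs_T$, then $Gz+BY$ would be constant on $[0,T]$, and
this constant would be zero since $Y=0$ on $[t_*,T]$. But $G^{-1}B$ is
bounded on $H^s$, so $Y_t=-G^{-1}BY$ and $Y(0)=0$ would force
$Y\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jacobi}]
Write $\psi=\varphi\circ\eta$, and let $z$ be the velocity of the closed
curve $\eta$. By \eqref{product} and \eqref{momentum},
\begin{equation*}
E(\psi)-E(\varphi)=Q(z)+2\int_0^T(m,z)\,dt.
\end{equation*}
As $\sup_t\delta(\psi,\varphi)\to0$, both $\eta(t)$ and
$\eta(\tau)\circ\eta(t)^{-1}$ tend to $Id$ for $\delta$, uniformly in
$t$ and $\tau$. On the circle the winding number is then zero. Lemmas
\ref{area} and \ref{continuity} give
\begin{equation}\label{expansion}
E(\psi)-E(\varphi)=(1+o(1))\,Q(z)+2\int_0^T(PY,z)\,dt,
\end{equation}
where $o(1)$ tends to zero with $\sup_t\delta(\psi,\varphi)$, whatever
the size of $z$.

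Assume that there is no conjugate time in $(0,T]$. Suppose that there
are curves $\psi_n=\varphi\circ\eta_n\ne\varphi$, with the endpoints of
$\varphi$, such that $\sup_t\delta(\psi_n,\varphi)\to0$ and
$E(\psi_n)\le E(\varphi)$. Let $\hat z_n=z_n/Q(z_n)^{1/2}$ be the
normalized velocity of $\eta_n$. Along a subsequence
$\hat z_n\rightharpoonup z$, and \eqref{expansion} yields
\begin{equation}\label{limit}
Q(z)\le1,\qquad2\int_0^T(PY,z)\,dt\le-1.
\end{equation}
Let us check that $Y(T)=0$. On the circle,
$\int_0^T\hat z_n\circ\eta_n\,dt=0$. Since $H^s$ embeds in a H\"older
space, $\hat z_n\circ\eta_n-\hat z_n\to0$ in $L^2([0,T];L^\infty)$, and
the claim follows. If $\dim M\ge2$, then \eqref{unitary} gives
\begin{equation*}
\int_0^T\bigl(\Lie_{\hat z_n}f,U_{\eta_n}^{-1}h\bigr)\,dt=0,\qquad
f,h\in C^\infty(M).
\end{equation*}
By \eqref{strong} we can pass to the limit and get $\Lie_{Y(T)}f=0$ for
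all $f$. Taking first $f=1$ and then arbitrary $f$, we find $Y(T)=0$.
So $z\in\Hs_T$. By \eqref{index} and \eqref{limit}, $z\ne0$ and
$I(z)\le0$, contrary to Lemma \ref{positivity}.

If there is a conjugate time in $(0,T)$, then Lemma \ref{positivity} and
density provide a smooth $z\in\Hs_T$ with $I(z)<0$. Let
$\eta_\varepsilon(t)$ be the time-$\varepsilon$ flow of the vector field
$Y(t)$. This closed curve has velocity $\varepsilon z+O(\varepsilon^2)$.
By \eqref{expansion} and \eqref{index},
$E(\varphi\circ\eta_\varepsilon)-E(\varphi)
=\varepsilon^2I(z)+o(\varepsilon^2)$, which is negative for small
$\varepsilon$.
\end{proof}

\section{Comments}

We return to the circle and look more closely at the threshold. For a
metric with symbol $a$, the rotations $R_t(x)=x+t$ form a geodesic of
speed $a(0)^{1/2}$, by \eqref{euler}. We compare it with travelling
waves, in the spirit of \cite{MM,BBHM}.

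\begin{prop}\label{waves}
For every symbol $a$, every $\theta>0$ and every integer $N\ge1$,
\begin{equation*}
d(Id,R_\theta)\le\Bigl(\theta+\frac1N\Bigr)S_N^{-1/2}.
\end{equation*}
\end{prop}

\begin{proof}
For $n\ge1$ let $\sigma_n=\sum_{\abs{j}\le n}1/a(Nj)$ and
\begin{equation*}
f(x)=\frac1{\sigma_n}\sum_{\abs{j}\le n}\frac{e^{2\pi iNjx}}{a(Nj)}.
\end{equation*}
Then $\max f=f(0)=1$ and $\norm{f}=\sigma_n^{-1/2}$. Consider the flow
of $\lambda f(x-t)$, where $0\le\lambda<1$. In the coordinate $y=x-t$ it
obeys $\dot y=\lambda f(y)-1$, so every trajectory is displaced by
$-1/N$ in the time
\begin{equation*}
\tau(\lambda)=\int_0^{1/N}\frac{dy}{1-\lambda f(y)}.
\end{equation*}
The function $\tau$ is continuous, with $\tau(0)=1/N$. It tends to
infinity as $\lambda\uparrow1$, because $1-f(y)=O(y^2)$. Choose
$\lambda$ with $\tau(\lambda)=\theta+1/N$. At that time the flow reaches
$R_\theta$, along a curve of length at most
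$(\theta+1/N)\sigma_n^{-1/2}$. Let $n\to\infty$.
\end{proof}

\begin{thm}\label{symbols}
Let the symbol $a$ be nondecreasing in $\abs{k}$ and satisfy
$a(2k)\le Ca(k)$. The following are equivalent:

\textup{(i)} $\sum_{k}1/a(k)<\infty$;

\textup{(ii)} every geodesic is locally minimizing;

\textup{(iii)} the geodesic distance does not vanish identically.
\end{thm}

\begin{proof}
Lemma \ref{embedding} and Theorem \ref{criterion} show that (i) implies
(ii). Applying (ii) to the rotations gives (iii). Suppose now that
$S_1=\infty$. We use the normal subgroup argument of \cite{MM,BBM}. By
right-invariance, $\Diff_0=\{\chi;\ d(Id,\chi)=0\}$ is a subgroup, and
it contains the rotations by Proposition \ref{waves}.

Each $\Ad_\varphi$ is bounded on $H^r$ for all real $r$. Hence
$\Pi_i\Ad_\varphi\Pi_j$ has $L^2$ operator norm at most
$C_r2^{-r\abs{i-j}}$ for every $r>0$. Moreover, $\norm{\xi}^2$ is
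comparable to $\sum_ja(2^j)\norm{\Pi_j\xi}_0^2$, and
$a(2^i)\le C^{\abs{i-j}}a(2^j)$. By Schur's test, $\Ad_\varphi$ is
bounded for $\norm{\cdot}$. Left translations are therefore Lipschitz
for $d$, so $\Diff_0$ is normal. The group $\Diff$ is simple by the
theorem of Herman and Thurston \cite{Ban}. Thus $\Diff_0=\Diff$, and
(iii) fails.
\end{proof}

For instance, the symbol $(1+\abs{k})\log^\beta(2+\abs{k})$,
$\beta\ge0$, has the minimizing property exactly when $\beta>1$.

Some regularity of the symbol is needed in Theorem \ref{symbols}. Take
$a(\pm4^j)=2^j$ for $j\ge1$, and $a(k)=1+k^2$ otherwise. Then
$\norm{\xi}_{L^\infty}\le S_1^{1/2}\norm{\xi}$ with $S_1<\infty$, so $d$
separates points. However, $S_N\ge1+2N^{-1/2}$ for $N=4^j$. Letting
$j\to\infty$ in Proposition \ref{waves}, we find $d(Id,R_\theta)<\theta$
for every $\theta>0$. So for arbitrary right-invariant metrics, a
nondegenerate distance does not imply the minimizing property.

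The criterion \eqref{small} has the correct order of magnitude at the
threshold. For the $H^s$ metric with $1/2<s\le1$, let $T_s$ be the
supremum of the $\theta$ for which $t\mapsto R_t$ is minimizing on
$[0,\theta]$. Then, with absolute constants $c,C>0$,
\begin{equation*}
c\,(2s-1)\le T_s\le C\,(2s-1).
\end{equation*}
The lower bound is \eqref{small} with $K=\abs{m}=1$ and
$\kappa^2\le C/(2s-1)$. For the upper bound, put $\epsilon=2s-1$ and
$N=\lceil1/\epsilon\rceil$. Then
$S_N\ge1+cN^{-1-\epsilon}/\epsilon\ge1+c'$, so Proposition \ref{waves}
gives $d(Id,R_\theta)\le(\theta+\epsilon)/\sqrt{1+c'}$. This is less
than $\theta$ once $\theta>C\epsilon$.

Below the threshold the chart property is lost as well. For $s=0$ it is
shown in \cite{CK0} that $\rexp$ is not a local $C^1$ diffeomorphism,
and the role of the value $1/2$ for the smoothness of $\rexp$ is
remarked on in \cite{BKP}. In between, even injectivity fails.

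\begin{prop}\label{noninjective}
For the $H^s$ metric on the circle with $0<s<1/2$, every neighborhood of
zero in $\X$ contains the initial velocities of two distinct geodesics
from $Id$ that meet at time one.
\end{prop}

\begin{proof}
Fix $N\ge1$. Let $X$ be the space of even $1/N$-periodic $H^1$ functions
with zero mean. For $f\in X$ near zero, put
\begin{equation*}
\Phi(\beta,f)=f+\beta A^{-1}(1-\Pi_0)(1+f)^{-2}\in X.
\end{equation*}
This map is smooth, $\Phi(\beta,0)=0$, and
$D_f\Phi(\beta,0)=1-2\beta A^{-1}$ is Fredholm of index zero. At
$\beta_0=a(N)/2$ its kernel is spanned by $e=\cos2\pi Nx$, and
$\partial_\beta D_f\Phi(\beta_0,0)e=-2e/a(N)$ is not in its range. These
are the hypotheses of the Crandall--Rabinowitz theorem \cite{CR}, by
which $(\beta_0,0)$ is a limit of zeros $(\beta,f)$ of $\Phi$ with
$f\ne0$. Since $A^{-1}$ gains $2s>0$ derivatives, iterating the equation
$\Phi=0$ shows that these $f$ are smooth and tend to zero in $C^\infty$.

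The function $W=1+f>0$ satisfies $AW=\alpha-\beta W^{-2}$, where
$\alpha=1+\beta\int_\Circle W^{-2}$. Set
\begin{equation*}
\lambda=\int_0^{1/N}\frac{dx}{W},\qquad c=\lambda\alpha,\qquad
u_0=c-\lambda W.
\end{equation*}
Then $(u_0-c)^2Au_0=\lambda^3\beta$ is constant, so $u_0(x-ct)$ solves
\eqref{euler}. In the coordinate $y=x-ct$ its flow obeys
$\dot y=-\lambda W(y)$. By the choice of $\lambda$, every trajectory is
displaced by $-1/N$ in unit time. The geodesic with the nonconstant
initial velocity $u_0$ therefore reaches $R_{c-1/N}$ at time one, as
does the geodesic with constant velocity $c-1/N$. As
$(\beta,f)\to(\beta_0,0)$, both velocities converge in $C^\infty$ to the
constant $a(N)/(2N)$. This constant is arbitrarily small for large $N$,
because $s<1/2$.
\end{proof}

On the circle, then, the exponential map of the $H^s$ metric is a smooth
local chart exactly when $s\ge1/2$, and short geodesics are minimizing
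exactly when $s>1/2$. We have not determined the weakest norm in which
the initial velocity has to be small. Condition \eqref{small} involves
its $H^{2s+1}$ norm on the circle, and the $C^1$ norm of the momentum in
higher dimensions. We do not claim that these norms are optimal.

\end{document}
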